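\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\pair}[2]{\langle #1 , #2 \rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\title[reflexive and not distortable]{Reflexive Banach spaces \\ need not be distortable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A reflexive Banach space is constructed which is not distortable.
Thus \(c_0\) and \(\ell^1\) are not the only obstructions to distortion.
This is deduced from an exact computation: every infinite dimensional subspace of the dual of
Tsirelson's space with parameter \(\theta\) has distortion \(1/\theta\).
\end{abstract}

\maketitle

\section{Introduction}

Suppose that \((X,\|\cdot\|)\) is an infinite dimensional real Banach space and that \(|\cdot|\) is an
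equivalent norm on \(X\).
For an infinite dimensional subspace \(Y\), put
\[
d(Y,|\cdot|) := \sup \{ |f|/|g| \,:\, f,g \in Y \text{ and } \|f\| = \|g\| = 1\}.
\]
The \emph{distortion} of \(X\) is
\[
D(X) := \sup_{|\cdot|} \ \inf_{Y} \ d(Y,|\cdot|).
\]
The space is \emph{distortable} if \(D(X) > 1\) and \emph{arbitrarily distortable} if \(D(X) = \infty\).
Restricting norms shows that \(D(X) \leq D(Y)\) whenever \(Y \subseteq X\).

James \cite{James} proved that \(c_0\) and \(\ell^1\) are not distortable, and so neither is any space
containing one of them.
The solution of the distortion problem by Odell and Schlumprecht \cite{OS}, combined with earlier work of
Milman \cite{Milman}, provides a partial converse:
\begin{quote}
\emph{A Banach space which contains neither \(c_0\) nor \(\ell^1\) has a distortable subspace.}
\end{quote}
This leaves open whether such a space must itself be distortable.

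The question is tied to that of which values \(D\) can take.
The first distortable space was Tsirelson's \cite{Tsirelson}, \cite{FJ}, and
the first arbitrarily distortable one was Schlumprecht's \cite{Schlumprecht}.
Schlumprecht asked whether there is anything in between.
Problems 11 and 12 of \cite{DLT} record this question, along with Rosenthal's question of whether
Tsirelson's space or its dual is an example.
The results of \cite{MT}, \cite{Maurey}, and \cite{TJ} show that a space with no arbitrarily distortable
subspace has to resemble these two.
The closest earlier work on upper estimates is \cite{OTW} and \cite{OT}, where bounds are obtained
for special classes of norms on Tsirelson's space.
We know of no published computation of a finite value of \(D\) other than \(1\).

In this article we will show that the converse to James's theorem is false.

\begin{thmA}
There is a reflexive Banach space with an unconditional basis which is not distortable.
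\end{thmA}

The building blocks are the duals \(T_\theta^*\) of the Tsirelson spaces with parameter \(0 < \theta < 1\).
Knowing that their distortion is finite would not be enough; it has to tend to \(1\) with \(\theta\).
We will determine it exactly.

\begin{thmB}
If \(Y\) is an infinite dimensional subspace of \(T_\theta^*\), then \(D(Y) = 1/\theta\).
In particular, the distortion of Tsirelson's original space \(T_{1/2}^*\) is \(2\).
\end{thmB}

The method has a parallel in Moore's refutation of the nonassociative form of Hindman's theorem \cite{Moore}.
There a product is subjected to a recursively defined test in which the left factor dictates
how many levels of the right factor are inspected.
Since the right factor is chosen later, it can be assembled level by level so as to pass the inspection.
The unit ball of \(T_\theta^*\) is also generated by admissible nonassociative products,
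and an arbitrary norm turns out to act on them like such a test.
The part of a norming functional which has been spent on the earlier blocks
dictates which later blocks will be recognized and how widely they must branch.
We will define these tests by recursion and pass them one level at a time.
The outcome is the opposite of Moore's.
A mean has only one unit of mass to divide among incompatible tests, whereas
one block of norm at most \(1\) in \(T_\theta^*\) can hold an answer to every test which the
earlier blocks might dictate.
The main difficulty is to avoid losing a constant factor at each level.
The argument is special to the dual and gives no upper bound for \(T_\theta\) itself.

Several ideas are borrowed.
The lower bound in Theorem B is a dual form of the known proof that \(T_{1/2}\) is
\((2-\epsilon)\)-distortable (see \cite{OS_survey}), and Claim \ref{block_claim} is a variant of the usual
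estimates for block sequences \cite{CJT}, \cite{Schlumprecht}.
The functions \(V_s\) below are values of games similar to those of \cite{Gowers} and \cite{MMT}.
Cutting a vector at places where it is small goes back to Johnson \cite{Johnson}.

From now on all subspaces are infinite dimensional.
The space of finitely supported real sequences indexed by the positive integers is denoted \(c_{00}\), and
\(\pair{f}{x} := \sum_t f(t)x(t)\).
Intervals are intervals of integers, and \(Ex\) is the restriction of \(x\) to \(E\).
We write \(E < E'\) if every element of \(E\) is less than every element of \(E'\), and
\(N < x\) if \(x\) is supported in \((N,\infty)\).
Vectors are \emph{successive} if they are supported in intervals \(E_1 < E_2 < \cdots\).
A \emph{block subspace} is the linear span of an infinite sequence of successive nonzero elements of \(c_{00}\).

\section{Subspaces of \(T_\theta^*\) have distortion at least \(1/\theta\)}

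Fix \(0 < \theta < 1\).
Let \(K\) be the smallest subset of \(c_{00}\) which contains \(0\) and the signed unit vectors and which contains
\(\theta(f_1 + \cdots + f_n)\) whenever \(f_1,\ldots,f_n\) are successive nonzero elements of \(K\) supported in
\([n,\infty)\).
Tsirelson's space \(T = T_\theta\) is the completion of \(c_{00}\) under
\[
\|x\|_T := \max_{f \in K} \pair{f}{x}.
\]
Set \(X := T^*\) and let \(\|\cdot\|\) denote its norm.
We will use that \(T\) is reflexive and that the unit vectors form a \(1\)-unconditional basis of
both \(T\) and \(X\); see \cite{FJ}, \cite{CS}.
If \(Y\) is a block subspace of \(X\), then \(B_Y := \{h \in Y : \|h\| \leq 1\}\).

An equivalent norm on a subspace of \(X\) extends to an equivalent norm on \(X\).
Moreover, if \(Y\) is any subspace and \(\eta > 0\), then there are a block subspace \(Y'\) and a linear
\(S:Y' \to Y\) with \(\|Sf - f\| \leq \eta \|f\|\) for all \(f \in Y'\).
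Because of these two standard observations, we need only work with block subspaces and with norms defined on
all of \(X\).

For \(N \geq 1\), define an equivalent norm on \(T\) by
\[
\|x\|_N := \sup \Big\{ \sum_{i=1}^n \|E_i x\|_T \,:\, n \leq N \text{ and } E_1 < \cdots < E_n
\text{ are intervals} \Big\}.
\]
The first of the next two facts is immediate from the definition of \(K\).

\begin{fact} \label{adm_fact}
If \(E_1 < \cdots < E_n\) are subintervals of \([n,\infty)\), then \(\theta \sum_i \|E_i x\|_T \leq \|x\|_T\).
Dually, if \(h_1,\ldots,h_n\) are successive, supported in \([n,\infty)\), and of norm at most \(1\) in \(X\),
then \(\|\theta \sum_i h_i\| \leq 1\).
\end{fact}

\begin{fact} \label{flat_fact}
For every block subspace \(Y\), every \(N \geq 1\), and every \(0 < \delta < 1\), there are \(u \in B_Y\) and
\(x \in c_{00}\) such that
\(N < u\), \(\supp x \subseteq \supp u\), \(\|x\|_N \leq 1\), and \(\pair{u}{x} \geq 1-\delta\).
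\end{fact}

\begin{proof}
This is James's blocking argument.
Set \(\eta := \delta/2\) and fix \(k\) and \(r\) with \(k/(k+N) \geq 1-\eta\) and \((1-\eta)^{-r} > 1/\theta\).
Take \(k^r\) successive unit vectors of \(Y\) supported beyond \(N + k^r\).
By Fact \ref{adm_fact} their sum has norm at most \(1/\theta\).
Add them in consecutive groups of \(k\), do the same with the resulting vectors, and continue for \(r\) rounds.
By the choice of \(r\), some group \(g_1,\ldots,g_k\) satisfies
\(\min_i \|g_i\| \geq (1-\eta) \|\sum_i g_i\|\).
Rescale so that \(u := \sum_i g_i\) has norm \(1\).
Choose \(y_i\) supported in \(\supp g_i\) with \(\|y_i\|_T = 1\) and \(\pair{g_i}{y_i} = \|g_i\|\), and put
\(x := (k+N)^{-1} \sum_i y_i\).
Given at most \(N\) successive intervals, there are fewer than \(k+N\) pairs consisting of one of these
intervals and a \(y_i\) whose support it meets.
Hence \(\|x\|_N \leq 1\).
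Also \(\pair{u}{x} \geq (1-\eta)^2 \geq 1-\delta\).
\end{proof}

Call \((u_k,x_k)_{k \geq 1}\) a \emph{\(\delta\)-flat sequence} in \(Y\), with \emph{markers}
\(1 \leq m_0 < m_1 < \cdots\), if for every \(k \geq 1\):
\begin{itemize}

\item \(u_k\) is in \(B_Y\), and both \(u_k\) and \(x_k\) are supported in \((2m_{k-1},m_k]\);

\item \(\|x_k\|_{m_{k-1}} \leq 1\) and \(\pair{u_k}{x_k} \geq 1-\delta\).

\end{itemize}
Fact \ref{flat_fact} allows such sequences to be built recursively, with each \(u_k\) as far out as we please.
Given one, define for \(c \in c_{00}\) and \(l \geq 0\)
\[
\nu(c) := \max \Big\{ \sum_k a_k c_k \,:\, \Big\|\sum_k a_k u_k \Big\| \leq 1 \Big\},
\qquad
R_l(c) := \theta \max \sum_{i=1}^n \nu(E_i c).
\]
The second maximum is over \(1 \leq n \leq 2m_l\) and nonempty subintervals \(E_1 < \cdots < E_n\) of
\((l,\infty)\).
Both \(\nu\) and \(R_l\) are monotone functions of \((|c_k|)_k\).
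Since \(1-\delta \leq \|u_k\| \leq 1\), we have
\[
\max_k |c_k| \leq \nu(c) \leq (1-\delta)^{-1} \sum_k |c_k|.
\]
Since \(2m_l < u_k\) for \(k > l\), Fact \ref{adm_fact} gives \(R_l(c) \leq \nu(c)\).

\begin{claim} \label{block_claim}
For every \(c \in c_{00}\) there is an \(l \geq 0\) such that
\[
\Big\| \sum_k c_k x_k \Big\|_T \leq \max_k |c_k| + R_l(c).
\]
\end{claim}

\begin{proof}
For nonzero \(f \in K\), let \(l(f)\) be the least \(l\) with \(\min \supp f \leq m_l\).
Then \(\pair{f}{x_k} = 0\) for \(k < l(f)\), and \(|\pair{f}{x_k}| \leq 1\) for every \(k\).
It therefore suffices to show that for all \(c\)
\[
\sum_{k > l(f)} |c_k| \, |\pair{f}{x_k}| \leq R_{l(f)}(c).
\]
We argue by induction on the construction of \(f\).
If \(f\) is a signed unit vector, the left side is \(0\).

Suppose that \(f = \theta(f_1 + \cdots + f_n)\) as in the definition of \(K\), and put \(l := l(f)\), so that
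\(n \leq m_l\).
Set \(l_i := l(f_i)\), \(l_{n+1} := \infty\), and \(E_i := \{k : l_i < k < l_{i+1}\}\).
If \(k \in E_i\), then \(\pair{f}{x_k} = \theta \pair{f_i}{x_k}\).
By the inductive hypothesis applied to \(f_i\) and \(E_i c\), the indices in \(E_i\) contribute at most
\(\theta R_{l_i}(E_i c) \leq \theta \nu(E_i c)\) to the sum.
Every other \(k > l\) is one of \(l_2,\ldots,l_n\).
For such a \(k\) we have \(n \leq m_{k-1}\) and hence \(|\pair{f}{x_k}| \leq \theta \|x_k\|_n \leq \theta\).
Its contribution is thus at most \(\theta \nu(\{k\}c)\).
The nonempty \(E_i\) and these singletons are at most \(2m_l\) disjoint subintervals of \((l,\infty)\),
so the total is at most \(R_l(c)\).
\end{proof}

We can now prove the lower bound.
Let \(|\cdot|_n\) be the norm on \(X\) dual to \(\|\cdot\|_n\), let \(Y\) be a block subspace,
and take a \(\delta\)-flat sequence in \(Y\) with \(m_0 \geq n\).
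On the one hand, \(\|u_1\| \leq 1\) and \(|u_1|_n \geq \pair{u_1}{x_1} \geq 1-\delta\).
On the other hand, \(g := u_1 + \cdots + u_n\) satisfies \(|g|_n \leq 1\), while Claim \ref{block_claim} gives
\[
\|g\| \geq \frac{\pair{g}{x_1 + \cdots + x_n}}{\|x_1 + \cdots + x_n\|_T}
\geq \frac{(1-\delta) n}{1 + \theta n/(1-\delta)}.
\]
Letting \(\delta\) tend to \(0\), we obtain \(d(Y,|\cdot|_n) \geq n/(1+\theta n)\).
As \(Y\) and \(n\) were arbitrary, every subspace of \(X\) has distortion at least \(1/\theta\).

\section{No norm distorts a subspace of \(T_\theta^*\) by more than \(1/\theta\)}

For the duration of this section, fix an equivalent norm \(|\cdot|\) on \(X\) and a block subspace \(Y_0\).
We will find block subspaces of \(Y_0\) on which \(d(\cdot,|\cdot|)\) is as close to being at most
\(1/\theta\) as we wish.

Write \(Y' \preceq Y\) if all but finitely many of the blocks spanning \(Y'\) lie in \(Y\).
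Every \(\preceq\)-decreasing sequence has a lower bound contained in its first term.

\begin{fact} \label{stab_fact}
Suppose that countably many bounded real functions are defined on the block subspaces and that each is
monotone with respect to \(\preceq\).
Then every block subspace contains a block subspace \(Y\) such that each of the functions
is constant on \(\{Y' : Y' \preceq Y\}\).
\end{fact}

Indeed, for one function and one \(\eta > 0\), we may pass to a subspace where the function is within \(\eta\) of its
infimum over further subspaces.
We do this successively for all of the functions and all rational \(\eta > 0\), and then take a lower bound.

Apply Fact \ref{stab_fact} to the function
\[
Y \mapsto \lim_{N \to \infty} \sup \{|h| \,:\, h \in B_Y \text{ and } N < h\}.
\]
After shrinking \(Y_0\) and rescaling \(|\cdot|\), we may assume that it takes the value \(1\) at every
\(Y \preceq Y_0\).
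Let \(W \subseteq T\) be the dual unit ball of \(|\cdot|\) and set
\[
M := \sup_{x \in W} \|x\|_T, \qquad A := \{z \in c_{00} : \|z\|_T \leq M\}, \qquad L := 2/\theta.
\]
Notice that \(A\) is closed under restrictions.

The tests are functions \(V_s\) on \(c_{00}\), indexed by finite sequences \(s\) of nonnegative integers.
We write \((j)^n s\) for the result of putting \(n\) copies of \(j\) in front of \(s\).
Together with a block subspace \(Y \subseteq Y_0\), the tests will satisfy:
\begin{itemize}

\item \(V_\emptyset(v) = -L \dist(v,W)\), where distance is measured in \(T\);

\item for every block subspace \(Y' \subseteq Y\),
\begin{equation} \label{V_def}
V_{(j)s}(v) = \lim_{N \to \infty} \sup
\{ \theta^j \pair{h}{z} + V_s(v+z) \,:\, h \in B_{Y'},\ z \in A,\ N < h,\ N < z \}.
\end{equation}

\end{itemize}
One should think of \(v\) as the part of a norming functional which has already been chosen, and of \(s\) as
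listing the levels of the pieces which remain to be inspected.

To arrange \eqref{V_def}, proceed by recursion on the length of \(s\).
Suppose that \(Y_m\) has been chosen and that the \(V_s\) with \(s\) of length \(m\) have been defined and are
\(L\)-Lipschitz with respect to \(\|\cdot\|_T\).
The right side of \eqref{V_def} is then \(L\)-Lipschitz in \(v\), and it is bounded and monotone in \(Y'\).
By Fact \ref{stab_fact}, there is a \(Y_{m+1} \subseteq Y_m\) below which it does not depend on \(Y'\),
for all \(j\), all \(s\) of length \(m\), and all \(v\) with rational entries.
By continuity the same is true for all \(v\), and we define \(V_{(j)s}(v)\) to be the common value.
Finally, let \(Y \subseteq Y_0\) be a lower bound for the \(Y_m\).

Let \(V^N_{(j)s}(v)\) denote the supremum in \eqref{V_def} for \(Y' = Y\).
The functions \(V^N_{(j)s}\) are \(L\)-Lipschitz and decrease to \(V_{(j)s}\).
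Hence the convergence is uniform on bounded subsets of finite dimensional spaces.

The next two claims say that the test \(V_{(0)}\) can take a value near \(1\),
and that one piece at level \(j\) can be traded for finitely many at level \(j+1\) at almost no cost.

\begin{claim} \label{start_claim}
For every \(\epsilon > 0\) there is a \(v \in c_{00}\) with \(V_{(0)}(v) > 1-\epsilon\).
\end{claim}

\begin{proof}
Choose \(h_k \in B_Y\) and \(y_k \in W\) such that \(k < h_k\) and \(\pair{h_k}{y_k} \to 1\).
We may assume that \((y_k)\) converges weakly to some \(y \in T\).
Let \(v\) be an initial segment of \(y\) with \(L\|y-v\|_T < \epsilon\), and let \(N\) be beyond its support.
Put \(z_k := (N,N_k] y_k\), where \(N_k\) is beyond the support of \(h_k\) and
\(\|(N_k,\infty) y_k\|_T < 1/k\).
Then \(z_k \in A\), \(\pair{h_k}{z_k} \to 1\), and
\[
\limsup_k \dist(v+z_k,W) \leq \lim_k \|[1,N]y_k - v\|_T \leq \|y-v\|_T.
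\]
Thus \(V^N_{(0)}(v) \geq 1 - L\|y-v\|_T\) for all large \(N\).
\end{proof}

\begin{claim} \label{unfold_claim}
For all \(j\), \(s\), \(v\), \(N\), and \(\epsilon > 0\), there are \(n \geq 1\) and \(z \in A\) such that
\(N < z\) and
\[
V_{(j+1)^n s}(v+z) > V_{(j)s}(v) - \epsilon.
\]
\end{claim}

\begin{proof}
Let \(\beta\) be the supremum of \(V_{(j+1)^n s}(v+z)\) over \(n \geq 1\) and \(z \in A\) with \(N < z\).
We must show that \(V_{(j)s}(v) \leq \beta\).
Fix \(0 < \delta < 1/2\) and put \(\delta_k := 2^{-k}\delta\).

We begin by building a \(\delta\)-flat sequence \((u_k,x_k)\) in \(Y\), with \(m_0 \geq M/(\theta\delta)\),
which has long gaps.
Given \(m_{k-1}\), fix an integer \(r \geq M/(\theta \delta_k)\).
Using uniform convergence, choose \(p_0 < p_1 < \cdots < p_r\) such that \(p_0 \geq r + 2m_{k-1}\) and
\begin{equation} \label{gap}
V^{p_{t+1}}_{(j+1)^q s}(v+w) \leq V_{(j+1)^q s}(v+w) + \delta_k
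\end{equation}
whenever \(t < r\), \(1 \leq q \leq 2m_{k-1}\), and \(w \in A\) is supported in \([1,p_t]\).
Call the intervals \((p_t,p_{t+1}]\) the \emph{gaps before \(u_k\)}.
Then choose \(u_k\) and \(x_k\) supported beyond \(p_r\).
By Fact \ref{adm_fact}, for each \(z \in A\) there is a gap \(J\) before \(u_k\) with \(\|Jz\|_T \leq \delta_k\).

Since \(X\) is reflexive, no tail of \((u_k)\) is equivalent to the basis of \(c_0\).
Consequently the span of the \(u_k\) contains a sequence of successive unit vectors all of whose
coefficients with respect to \((u_k)\) have absolute value at most \(\delta\).
Let \(Y'\) be the span of this sequence.

Now let \(h = \sum_k a_k u_k\) be in \(B_{Y'}\), so that \(|a_k| \leq \delta\) for all \(k\), and let
\(z \in A\) with \(N < z\).
Put \(c_k := \pair{u_k}{z}\) and observe that \(\nu(c) \leq M\).
By Fact \ref{adm_fact}, any \(m_0\) of the numbers \(|c_k|\) have sum at most \(M/\theta\).
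It follows that fewer than \(m_0\) of them exceed \(\delta\), and that these contribute at most
\(\delta M/\theta\) to \(\pair{h}{z} = \sum_k a_k c_k\).
Let \(c'\) be the result of replacing those entries of \(c\) by \(0\).
By unconditionality and Claim \ref{block_claim}, there is an \(l\) such that
\[
(1-\delta) \sum_k |a_k| |c'_k|
\leq \Big\langle \sum_k |a_k| u_k , \sum_k |c'_k| x_k \Big\rangle
\leq \delta + R_l(c).
\]
Since \(R_l(c) \leq \nu(c) \leq M\), this gives \(\pair{h}{z} \leq R_l(c) + C\delta\), where
\(C := M/\theta + 2 + 2M\).
By the definition of \(R_l\), there are \(1 \leq n \leq 2m_l\), nonempty subintervals \(E_1 < \cdots < E_n\) of
\((l,\infty)\), and \(h_i \in B_Y\) in the span of \(\{u_k : k \in E_i\}\) such that
\begin{equation} \label{split}
\pair{h}{z} \leq \theta \sum_{i=1}^n \pair{h_i}{z} + C\delta.
\end{equation}

Let \(k_i := \min E_i\), and let \(J_i\) be a gap before \(u_{k_i}\) with \(\|J_i z\|_T \leq \delta_{k_i}\).
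Deleting \(J_1,\ldots,J_n\) cuts \(z\) into pieces \(z_0,\ldots,z_n\), listed from left to right.
Each \(h_i\) is supported to the right of \(J_i\) and, if \(i < n\), to the left of \(J_{i+1}\).
Therefore \(\pair{h_i}{z} = \pair{h_i}{z_i}\).
Put \(w_i := z_0 + \cdots + z_i\).
For \(1 \leq i \leq n\), the vector \(w_{i-1}\) is in \(A\) and lies to the left of \(J_i\),
both \(h_i\) and \(z_i\) lie to the right of \(J_i\), and \(n \leq 2m_{k_i-1}\).
Hence \eqref{gap} yields
\[
\theta^{j+1} \pair{h_i}{z} + V_{(j+1)^{n-i}s}(v+w_i) \leq V_{(j+1)^{n-i+1}s}(v+w_{i-1}) + \delta_{k_i}.
\]
Adding these inequalities, we obtain
\[
\theta^{j+1} \sum_{i=1}^n \pair{h_i}{z} + V_s(v+w_n) \leq V_{(j+1)^n s}(v+z_0) + \delta \leq \beta + \delta.
\]
Since \(\|z-w_n\|_T \leq \delta\), it follows from \eqref{split} that
\[
\theta^j \pair{h}{z} + V_s(v+z) \leq \beta + (C+L+1)\delta.
\]
Applying \eqref{V_def} to \(Y'\), we see that \(V_{(j)s}(v) \leq \beta + (C+L+1)\delta\).
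As \(\delta\) was arbitrary, the claim follows.
\end{proof}

We turn to the construction of the subspace.
Fix \(0 < \epsilon < 1/2\) and put \(\epsilon_k := 2^{-k}\epsilon\).
By Claim \ref{start_claim}, there is a \(v_0\) with \(V_{(0)}(v_0) > 1-\epsilon\).
Choose \(N_0\) beyond the support of \(v_0\) and so large that
\begin{equation} \label{upper}
|h| \leq (1+\epsilon)\|h\| \quad \text{whenever } h \in Y \text{ and } N_0 < h.
\end{equation}
A \emph{state} is a pair \((v,s)\), and \(P_0\) is the set whose only element is the state \((v_0,(0))\).
The block \(g_k\) in the next claim answers all of the tests which can be dictated before stage \(k\).

\begin{claim} \label{build_claim}
There are finite sets of states \(P_0 \subseteq P_1 \subseteq \cdots\), integers \(N_0 < N_1 < \cdots\),
positive integers \(\varphi(k)\), and vectors \(g_k \in B_Y\) supported in \((N_{k-1},N_k]\) such that for all
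\(k \geq 1\) we have \(2\varphi(k) < g_k\) and, for each \((v,(j)s) \in P_{k-1}\):
\begin{enumerate}

\item \label{branch}
there are \(1 \leq n \leq \varphi(k)\) and a \(z\) supported in \((N_{k-1},N_k]\) such that
\(\pair{g_k}{z} = 0\), the state \((v+z,(j+1)^n s)\) is in \(P_k\), and
\[
V_{(j+1)^n s}(v+z) \geq V_{(j)s}(v) - \epsilon_k ;
\]

\item \label{leaf}
if \(|a| \geq \theta^j\), then there is a \(z\) supported in \((N_{k-1},N_k]\) such that
the state \((v+z,s)\) is in \(P_k\) and
\[
\pair{a g_k}{z} + V_s(v+z) \geq V_{(j)s}(v) - \epsilon_k .
\]

\end{enumerate}
\end{claim}

\begin{proof}
Suppose that \(P_{k-1}\) and \(N_{k-1}\) are given.
In what follows \(\pi = (v,(j)s)\) ranges over the states in \(P_{k-1}\) with a nonempty second coordinate.
By Claim \ref{unfold_claim}, there are \(n_\pi \geq 1\) and \(z_\pi\) with \(N_{k-1} < z_\pi\) and
\[
V_{(j+1)^{n_\pi} s}(v+z_\pi) > V_{(j)s}(v) - \epsilon_k/2 .
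\]
Let \(\varphi(k)\) be the largest \(n_\pi\).
Fix \(Q \geq N_{k-1} + 2\varphi(k)|P_{k-1}|\) beyond the supports of all of the \(z_\pi\).

Consider in turn each pair \((\pi,\sigma)\) with \(\sigma = \pm 1\).
Using \eqref{V_def} a total of \(n_\pi\) times, choose \(h_i^{\pi,\sigma} \in B_Y\) and \(z_i^{\pi,\sigma} \in A\)
for \(1 \leq i \leq n_\pi\) such that
\[
\theta^{j+1} \sum_i \pair{h_i^{\pi,\sigma}}{z_i^{\pi,\sigma}}
+ V_s \Big(v + z_\pi + \sum_i z_i^{\pi,\sigma} \Big) \geq V_{(j)s}(v) - \epsilon_k .
\]
We may take each pair \(h_i^{\pi,\sigma}, z_i^{\pi,\sigma}\) to be supported in a finite interval which lies to the right of
\(Q\) and of the intervals used for all earlier pairs.
By changing the sign of \(h_i^{\pi,\sigma}\) if necessary, we may also assume that
\(\pair{h_i^{\pi,\sigma}}{z_i^{\pi,\sigma}} \geq 0\).
Define
\[
g_k := \theta \sum_{\pi,\sigma,i} \sigma h_i^{\pi,\sigma}.
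\]
There are at most \(Q\) summands, so \(g_k\) is in \(B_Y\) by Fact \ref{adm_fact}.
Let \(N_k\) be beyond all of the intervals which were used.
Form \(P_k\) by adding to \(P_{k-1}\) the states
\((v+z_\pi,(j+1)^{n_\pi}s)\) and \((v+z_\pi+\sum_i z_i^{\pi,\sigma},s)\).

Condition (\ref{branch}) is witnessed by \(n_\pi\) and \(z_\pi\).
For (\ref{leaf}), let \(\sigma\) be the sign of \(a\) and let \(z := z_\pi + \sum_i z_i^{\pi,\sigma}\).
Then
\[
\pair{a g_k}{z} = |a| \, \theta \sum_i \pair{h_i^{\pi,\sigma}}{z_i^{\pi,\sigma}}
\geq \theta^{j+1} \sum_i \pair{h_i^{\pi,\sigma}}{z_i^{\pi,\sigma}},
\]
which is what is needed.
\end{proof}

Now fix \(a \in c_{00}\) and set \(f := \sum_k a_k g_k\).
For \(\lambda > 0\) and \(0 \leq p \leq q\), define by recursion on \(q-p\) the interval \((p,q]\) to be
\emph{\(\lambda\)-rich} if at least one of the following holds:
\begin{itemize}

\item \(|a_k| \geq \lambda\) for some \(k \in (p,q]\);

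\item there are \(p+1 = p_0 < p_1 < \cdots < p_{\varphi(p+1)} \leq q\) such that
every \((p_{i-1},p_i]\) is \(\theta\lambda\)-rich.

\end{itemize}
The last two claims show that a vector of large norm is rich and that a rich vector passes the tests.

\begin{claim} \label{poor_claim}
If \((p,q]\) is not \(\lambda\)-rich, then \(\| \sum_{p < k \leq q} a_k g_k \| \leq \lambda/\theta\).
\end{claim}

\begin{proof}
We use induction on \(q-p\), simultaneously for all \(\lambda\).
There is nothing to prove if \(p = q\), so suppose that \(p < q\) and put \(p_0 := p+1\).
For as long as possible, let \(p_i\) be the least element of \((p_{i-1},q]\) such that
\((p_{i-1},p_i]\) is \(\theta\lambda\)-rich.
Since \((p,q]\) is not \(\lambda\)-rich, this stops at some \(p_n\) with \(n < \varphi(p+1)\).

Partition \((p,q]\) into the singletons \(\{p_i\}\) for \(0 \leq i \leq n\), the intervals \((p_{i-1},p_i-1]\) for
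\(1 \leq i \leq n\), and the interval \((p_n,q]\).
The piece of the sum indexed by a singleton has norm at most \(\lambda\), because
\(|a_k| < \lambda\) for \(k \in (p,q]\).
The other intervals are not \(\theta\lambda\)-rich, so by induction their pieces have norm at most \(\lambda\) too.
There are at most \(2\varphi(p+1)\) pieces, and they are supported beyond \(2\varphi(p+1)\).
Fact \ref{adm_fact} completes the proof.
\end{proof}

\begin{claim} \label{rich_claim}
If \((p,q]\) is \(\theta^j\)-rich and \((v,(j)s) \in P_p\), then there is a \(v'\) such that
\((v',s) \in P_q\) and
\[
\pair{f}{v'-v} + V_s(v') \geq V_{(j)s}(v) - \sum_{p < k \leq q} \epsilon_k .
\]
\end{claim}

\begin{proof}
We again use induction on \(q-p\).
Observe that if \(z\) is supported in \((N_{k-1},N_k]\), then \(\pair{f}{z} = \pair{a_k g_k}{z}\).
If \(|a_k| \geq \theta^j\) for some \(k \in (p,q]\), then \(v'\) is provided by part (\ref{leaf}) of
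Claim \ref{build_claim} at stage \(k\).

Otherwise let \(p_0 < \cdots < p_{\varphi(p+1)}\) witness that \((p,q]\) is \(\theta^j\)-rich.
Part (\ref{branch}) at stage \(p_0 = p+1\) provides \(n \leq \varphi(p+1)\) and a state
\((w_0,(j+1)^n s) \in P_{p_0}\) such that \(\pair{f}{w_0-v} = 0\) and
\(V_{(j+1)^n s}(w_0) \geq V_{(j)s}(v) - \epsilon_{p_0}\).
Applying the inductive hypothesis to \((p_{i-1},p_i]\) for \(i = 1,\ldots,n\) in order, we obtain states
\((w_i,(j+1)^{n-i}s) \in P_{p_i}\) with
\[
\pair{f}{w_i - w_{i-1}} + V_{(j+1)^{n-i}s}(w_i) \geq V_{(j+1)^{n-i+1}s}(w_{i-1})
- \sum_{p_{i-1} < k \leq p_i} \epsilon_k .
\]
Adding these inequalities shows that \(v' := w_n\) works.
\end{proof}

Suppose now that \(\|f\| \leq L\) and that some \((0,q]\) is \(1\)-rich.
Apply Claim \ref{rich_claim} to the state \((v_0,(0))\).
Since \(\pair{f}{v_0} = 0\), we obtain a \(v'\) such that
\[
|f| \geq \pair{f}{v'} - L \dist(v',W) = \pair{f}{v'-v_0} + V_\emptyset(v') \geq 1 - 2\epsilon .
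\]
This applies when \(a\) is a unit vector, so the \(g_k\) are nonzero and span a block subspace \(Z \subseteq Y\).
By Claim \ref{poor_claim}, it also applies to every \(f \in Z\) with \(1/\theta < \|f\| \leq L\).
By homogeneity and \eqref{upper},
\[
\theta(1-2\epsilon) \|f\| \leq |f| \leq (1+\epsilon) \|f\|
\]
for all \(f \in Z\).
Letting \(\epsilon\) tend to \(0\) shows that every subspace of \(X\) has distortion at most \(1/\theta\).
Together with the previous section, this proves Theorem B.

\section{There is a reflexive space which is not distortable}

Let \(\theta_n := n/(n+1)\) and define
\[
\mathfrak{X} := \Big( \bigoplus_{n \geq 1} T^*_{\theta_n} \Big)_{\ell^2}.
\]
As an \(\ell^2\)-sum of reflexive spaces with \(1\)-unconditional bases,
\(\mathfrak{X}\) is reflexive and has a \(1\)-unconditional basis.
In particular it contains neither \(c_0\) nor \(\ell^1\).
It contains each \(T^*_{\theta_n}\) isometrically, so by Theorem B
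\[
1 \leq D(\mathfrak{X}) \leq D(T^*_{\theta_n}) = 1 + 1/n
\]
for every \(n\).
Hence \(D(\mathfrak{X}) = 1\), which proves Theorem A.

It follows that the passage to a subspace in the theorem of Milman, Odell, and Schlumprecht
cannot be avoided: every subspace of \(\mathfrak{X}\) has a distortable subspace, yet \(\mathfrak{X}\) is not
distortable.
Finally, \(\mathfrak{X}\), the spaces \(T_\theta^*\), and Schlumprecht's space together show that every
element of \([1,\infty]\) is the distortion of a reflexive Banach space.

\end{document}
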